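# The round three-sphere maximizes the determinant of the Laplacian in its conformal class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Richardson proved in 1994 that the round three-sphere and the flat cubic three-torus are local maxima of the determinant of the Laplacian among conformal metrics of fixed volume. We prove that both are global maxima and determine the cases of equality. On the sphere this is a three-dimensional counterpart of Onofri's theorem, and we prove a stronger inequality with an explicit remainder. We also show that the determinant is bounded above, at fixed volume, in every conformal class on every closed three-manifold.

## 1. Introduction

All manifolds are closed and connected, and all metrics are smooth. Let $\Delta_g\ge0$ be the Laplacian on functions and $\det'\Delta_g=\exp(-\zeta'(0))$ its zeta-regularized determinant, with the zero eigenvalue omitted. In dimension three,
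$$\mathcal D(g)=\frac{\det'\Delta_g}{\operatorname{Vol}(g)^{2/3}}$$
is scale invariant. We study the problem of maximizing $\mathcal D$ in a conformal class.

### Previous results

On $S^2$, the round metric maximizes $\det'\Delta$ at fixed area (Onofri [On]). Osgood, Phillips and Sarnak [OPS] extended this to constant curvature metrics in every conformal class on a surface. On $S^4$ and $S^6$ there are global extremal theorems for the *conformal* Laplacian [BCY, Br]. All these results rest on a Polyakov formula, which expresses the change of the determinant through local integrals. No such formula exists for $\Delta_g$ in dimension three.

To my knowledge, the best previous results in dimension three are the following.

* Richardson [Ri] proved that the round $S^3$ and the flat cubic torus are **local** maxima of $\mathcal D$ in their conformal classes.
* Okikiolu [Ok] extended the local result for $S^3$ to non-conformal deformations. She also showed that $S^7,S^{11},\dots$ are saddle points within their conformal classes. Møller and Ørsted [MØ] obtained related local results for conformally invariant functionals.
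* Sarnak and Strömbergsson [SS] found the global maximum in the finite-dimensional family of flat three-tori.

These results leave open whether Richardson's maxima are global, and even whether $\mathcal D$ is bounded above in a conformal class. We settle both questions.

### New results

Let $g_0$ be the unit round metric on $S^3$, and let $\overline R_g$ be the average scalar curvature of $g$. For $g=u^4g_0$ put
$$\mathsf d(g)=\inf_B\frac{\|u-B\|}{\|u\|}\in[0,1],\qquad \|f\|^2=\int_{S^3}\Big(f^2+\frac43|\nabla f|^2\Big)d\sigma .$$
Here $\sigma$ is the uniform probability measure, and $B$ ranges over the positive functions for which $B^4g_0$ has constant sectional curvature.

**Theorem 1.** *Every metric $g$ conformal to $g_0$ on $S^3$ satisfies*
$$\overline R_g\,{\det}'\Delta_g\le 6\,{\det}'\Delta_{g_0}\cdot e^{-\mathsf d(g)^2/500}. \tag{1}$$
*Consequently $\mathcal D(g)\le\mathcal D(g_0)$, with equality if and only if $g$ has constant sectional curvature.*

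**Theorem 2.** *On every closed three-manifold, $\mathcal D$ is bounded above in every conformal class.*

**Theorem 3.** *Let $g_0$ be the flat metric on $\mathbb R^3/\mathbb Z^3$. Every metric $g$ conformal to $g_0$ satisfies $\mathcal D(g)\le\mathcal D(g_0)$, with equality if and only if $g$ is a constant multiple of $g_0$.*

No symmetry, curvature sign or smallness is assumed. We make no claim about maximization across different conformal classes.

### Method

Our first step parallels work of Lesch [Le], who builds on Levit and Smilansky [LS]. He expresses the determinant of a Sturm–Liouville operator through solutions of the homogeneous equation. To do so he deforms the potential to that of a model operator and integrates the diagonal of the Green function along the deformation.

For $g=u^4g_0$, we first replace $\Delta_g$ by the Schrödinger operator whose homogeneous solution is $u$, and then make the same deformation. In dimension three the resulting formula has an extra factor $e^{-\Psi}$, where $\Psi$ is the trace of a convex function of a compact operator. We bound $\Psi$ from below with test operators built from $u$, chosen so that the potential cancels from the estimate.

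## 2. The determinant in terms of the homogeneous solution

Fix a three-manifold $(M,g_0)$ with Laplacian $\Delta$ and volume measure $d\mu$. Fix a strictly positive model operator $P=\Delta+W$ with $W$ smooth. The regularized diagonal of its Green function is
$$m_P(x)=\int_0^\infty\big(e^{-tP}(x,x)-(4\pi t)^{-3/2}\big)\,dt .$$
By the heat kernel expansion, the integral converges and $m_P$ is smooth.

Let $g=u^4g_0$ with $u>0$, and set
$$V=\frac{Pu}{u},\qquad H=P-V=\Delta-\frac{\Delta u}{u}.$$
Then
$$Hu=0,\qquad \int fHf\,d\mu=\int u^2|\nabla(f/u)|^2d\mu. \tag{2}$$

Let $\mathcal H$ be the real space $H^1(M)$ with inner product $\langle f,h\rangle=\int fPh\,d\mu$. Let $K=P^{-1}V$, so that $\langle f,Kh\rangle=\int Vfh\,d\mu$. This operator is unitarily equivalent to the Birman–Schwinger operator $\widetilde K=P^{-1/2}VP^{-1/2}$ on $L^2$. It is Hilbert–Schmidt, since $P^{-1/2}$ lies in the fourth Schatten class by Weyl's law.

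By (2), $1$ is a simple eigenvalue of $K$, with eigenvector $u$, and the eigenvalues $\kappa_j$ of $K$ on $u^\perp$ are less than $1$. Define
$$\phi(\kappa)=-\log(1-\kappa)-\kappa,\qquad \Psi(u)=\sum_j\phi(\kappa_j)<\infty .$$
The function $\phi$ is convex and nonnegative on $(-\infty,1)$.

**Proposition 4.** *With this notation,*
$$\frac{\det'\Delta_g}{\operatorname{Vol}(g)}=\frac{\det P}{\langle u,u\rangle}\,\exp\Big(1-\int m_PV\,d\mu-\Psi(u)\Big). \tag{3}$$

*Proof.* **Step 1: removing the conformal weight.** We show that
$$\frac{\det'\Delta_g}{\operatorname{Vol}(g)}=\frac{\det'H}{\int u^2d\mu}. \tag{4}$$
This is the standard argument for the absence of a conformal anomaly in odd dimensions [BØ, PR].

Since $\Delta_gf=u^{-5}H(uf)$, the unitary map $f\mapsto u^3f$ carries $\Delta_g$ to $u^{-2}Hu^{-2}$ on $L^2(d\mu)$. Put $\omega=\log u$ and $H_s=u^{-2s}Hu^{-2s}$ for $0\le s\le1$. Let $\Pi_s$ be the orthogonal projection onto $\ker H_s=\mathbb Ru^{1+2s}$.

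From $\partial_sH_s=-2(\omega H_s+H_s\omega)$ we obtain
$$\partial_s\zeta_{H_s}(z)=4z\operatorname{Tr}(\omega H_s^{-z}),$$
where the power is taken to be zero on the kernel. In dimension three, the small-time expansion of $\operatorname{Tr}(\omega e^{-tH_s})$ has no constant term. So the continuation of $\operatorname{Tr}(\omega H_s^{-z})$ equals $-\operatorname{Tr}(\omega\Pi_s)$ at $z=0$. Hence
$$\partial_s\log{\det}'H_s=4\operatorname{Tr}(\omega\Pi_s)=\partial_s\log\int u^{2+4s}d\mu .$$
Integrating over $[0,1]$ gives (4), since $\operatorname{Vol}(g)=\int u^6d\mu$.

**Step 2: deforming the potential.** For $0\le s<1$ the operator $P_s=P-sV=(1-s)P+sH$ is strictly positive. For large $\operatorname{Re}z$,
$$\partial_s\zeta_{P_s}(z)=\frac1{\Gamma(z)}\int_0^\infty t^z\operatorname{Tr}(Ve^{-tP_s})\,dt .$$
The integral continues analytically to $z=0$, where its value is $\int Vm_{P_s}d\mu$. Therefore
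$$\partial_s\log\det P_s=-\int Vm_{P_s}\,d\mu .$$

By Duhamel's formula, the trace norm of $e^{-tP_s}-e^{-tP}$ is $O(t^{-1/2})$ as $t\to0$. It decays exponentially as $t\to\infty$. We may thus integrate in trace norm:
$$\int V(m_{P_s}-m_P)\,d\mu=\operatorname{Tr}\big(V(P_s^{-1}-P^{-1})\big)=\operatorname{Tr}\frac{s\widetilde K^2}{1-s\widetilde K}=\partial_s\operatorname{Tr}\phi(sK).$$
Integrating in $s$ and separating the eigenvalue $1$ of $K$ gives
$$\det P_s=(1-s)\det P\,\exp\Big(s-s\int m_PV\,d\mu-\sum_j\phi(s\kappa_j)\Big). \tag{5}$$

**Step 3: the limit $s\uparrow1$.** The lowest eigenvalue of $P_s=H+(1-s)V$ is
$$\lambda(s)=(1-s)\frac{\langle u,u\rangle}{\int u^2d\mu}+O\big((1-s)^2\big).$$
The other eigenvalues stay away from zero, and the heat expansion is uniform in $s\in[0,1]$. The Mellin transform of $\operatorname{Tr}e^{-tP_s}-e^{-t\lambda(s)}$ therefore shows that $\det P_s/\lambda(s)\to\det'H$. Divide (5) by $\lambda(s)$, pass to the limit, and use (4). ∎

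## 3. Lower bounds for $\Psi$

For every orthonormal family $(e_j)$ in $u^\perp$, Jensen's and Bessel's inequalities give Peierls' inequality
$$\Psi(u)\ge\sum_j\phi(\langle e_j,Ke_j\rangle). \tag{6}$$

We also need a form of the Gibbs variational principle. Call $C$ *admissible* if it is a positive, invertible, self-adjoint operator on $\mathcal H$ and $C-1$ is Hilbert–Schmidt. For such $C$ put
$$\mathcal G(C)=\log{\det}_2C+\operatorname{Tr}\big(K(C-1)\big),$$
where $\log\det_2C=\operatorname{Tr}(\log C-C+1)$. This functional is continuous in the Hilbert–Schmidt norm [Si, Chapter 9]. If $C-1$ has finite rank, then
$$\mathcal G(C)=\log\det C-\operatorname{Tr}\big((1-K)(C-1)\big), \tag{7}$$
where $\det C$ is the Fredholm determinant.

**Lemma 5.** *For every admissible $C$,*
$$\Psi(u)\ge\mathcal G(C)+\log\frac{\langle u,C^{-1}u\rangle}{\langle u,u\rangle}. \tag{8}$$
*Equality holds if $C$ preserves $u^\perp$ and equals $(1-K)^{-1}$ there.*

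*Proof.* By spectral truncation and continuity, we may assume that $C-1$ has finite rank. Let $C'$ be the compression of $C$ to $u^\perp$. Choose an orthonormal eigenbasis $(e_j)$ of $C'$, with eigenvalues $c_j>0$.

The inequality $\log y\le y-1$, applied to $y=c(1-\kappa)$, gives
$$\phi(\kappa)\ge\log c-(c-1)(1-\kappa).$$
Insert this in (6), with $c=c_j$. Since $(1-K)u=0$, we obtain
$$\Psi(u)\ge\log\det C'-\operatorname{Tr}\big((1-K)(C-1)\big).$$
Cramer's rule gives $\det C'=\det C\,\langle u,C^{-1}u\rangle/\langle u,u\rangle$. This proves (8).

In the stated equality case, $Cu=cu$ for some $c>0$. The definition of $\mathcal G$ then gives $\mathcal G(C)=\log c+\Psi(u)$. ∎

If $D$ is admissible, $U$ is invertible and $U-1$ has finite rank, then
$$\mathcal G(UDU^*)=\mathcal G(D)+2\log|\det U|-\operatorname{Tr}\big((1-K)(UDU^*-D)\big). \tag{9}$$
This follows from (7) when $D-1$ has finite rank. The general case follows by approximation, because the rank of $UDU^*-D$ stays bounded.

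## 4. The sphere: proof of Theorem 1

### 4.1. Reduction to an inequality for $\Psi$

Take $P=\Delta+\frac34$, the conformal Laplacian of $g_0$. Its eigenvalues are $n^2-\frac14$, with multiplicity $n^2$, for $n\ge1$. By symmetry $m_P$ is constant, and its integral is
$$\zeta_P(1)=\zeta_{\rm Riemann}(0)+\sum_{n\ge1}\frac1{4n^2-1}=-\frac12+\frac12=0.$$
So $m_P=0$. Also $R_g\,d\mu_g=8uPu\,d\mu$. Thus (3) becomes
$$\overline R_g\,{\det}'\Delta_g=8e\det P\cdot e^{-\Psi(u)}. \tag{10}$$
With $\Psi_0=\Psi(1)$, inequality (1) is therefore equivalent to
$$\Psi(u)-\Psi_0\ge \mathsf d(g)^2/500. \tag{11}$$

For the rest of this section, integrals are taken against $\sigma$, and $\bar f=\int f$. We multiply the inner product of $\mathcal H$ by a constant so that
$$\langle f,h\rangle=\int fLh,\qquad L=1+\tfrac43\Delta .$$
This changes neither $K$ nor the results of Section 3. We now write $V=Lu/u$, so that again $\langle f,Kh\rangle=\int Vfh$. Put
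$$q(f)=\langle f,(1-K)f\rangle=\frac43\int u^2|\nabla(f/u)|^2 .$$
The coordinate functions $x_1,\dots,x_4$ satisfy $\sum x_i^2=1$ and $|\nabla x_i|^2=1-x_i^2$. Hence
$$\sum_{i=1}^4q(x_if)=q(f)+4\int f^2. \tag{12}$$

Let $\mathcal H_\ell$ be the space of spherical harmonics of degree $\ell$. Its dimension is $d_\ell=(\ell+1)^2$, and $L^{-1}$ acts on it by
$$\beta_\ell=\frac3{(2\ell+1)(2\ell+3)};\qquad \beta_0=1,\quad\beta_1=\frac15,\quad\beta_2=\frac3{35}.$$
Thus $\Psi_0=\sum_{\ell\ge1}d_\ell\phi(\beta_\ell)$. Two telescoping sums give
$$\sum_{\ell\ge2}\frac{d_\ell\beta_\ell^2}{1-\beta_\ell}=\frac34\sum_{n\ge3}\Big(\frac1{n^2-1}-\frac1{4n^2-1}\Big)=\frac34\Big(\frac5{12}-\frac1{10}\Big)=\frac{19}{80}. \tag{13}$$
Since $\phi(\kappa)\le\kappa^2/(2(1-\kappa))$ for $0\le\kappa<1$, it follows that
$$\sum_{\ell\ge2}d_\ell\phi(\delta\beta_\ell)\le\frac{19}{160}\delta^2\qquad(0\le\delta\le1). \tag{14}$$
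In particular,
$$\Psi_0\le4\log\frac54-\frac45+\frac{19}{160}<0.212. \tag{15}$$

A conformal diffeomorphism $\gamma$ with Jacobian $J_\gamma$ acts by $u_\gamma=J_\gamma^{1/6}\,u\circ\gamma$, so that $u_\gamma^4g_0=\gamma^*g$. This action is isometric on $\mathcal H$ and preserves $\mathsf d$. By (10) it also preserves $\Psi$. Both $\Psi$ and $\mathsf d$ are unchanged when $u$ is multiplied by a positive constant.

Every conformal diffeomorphism has the form $\gamma_\xi\circ O$, where $O$ is orthogonal and
$$\gamma_\xi(x)=\xi+\frac{(1-|\xi|^2)(x+\xi)}{|x+\xi|^2},\qquad J_{\gamma_\xi}^{1/6}=\frac{(1-|\xi|^2)^{1/2}}{|x+\xi|},\qquad|\xi|<1. \tag{16}$$

### 4.2. Metrics far from the round ones

**Lemma 6.** *Either $\Psi(u)>\Psi_0+0.004$, or, after a conformal diffeomorphism and multiplication by a constant,*
$$u=1+v,\qquad v\perp\mathcal H_0\oplus\mathcal H_1,\qquad\|v\|^2<\tfrac53. \tag{17}$$

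*Proof.* We begin with Hersch's centering argument [He]. Consider the map
$$\xi\mapsto\|u\|^{-2}\int\gamma_\xi(x)\,uLu .$$
By dominated convergence it extends continuously to the closed unit ball, and it is the identity on the boundary. It therefore has a zero. Positivity of $uLu$ is not needed for this.

After a conformal diffeomorphism we thus have $\langle u,ux_i\rangle=\int x_i\,uLu=0$ for all $i$. After a rotation, the four functions $ux_i$ are also mutually orthogonal in $\mathcal H$. Put
$$S=\int u^2,\qquad A_i=q(ux_i)=\frac43\int u^2(1-x_i^2),\qquad \nu_i=\frac1{A_i}\int Vu^2x_i^2 .$$
Then $\|ux_i\|^2=A_i(1+\nu_i)$, so $\nu_i>-1$. Moreover,
$$0<A_i\le\tfrac43S,\qquad\sum A_i=4S,\qquad\sum A_i\nu_i=\|u\|^2 .$$
Label the coordinates so that $\nu_4$ is the smallest. Then
$$\|u\|^2=\sum_{i\le3}A_i(\nu_i-\nu_4)+4S\nu_4\le\tfrac43S(\nu_1+\nu_2+\nu_3). \tag{18}$$
By (6),
$$\Psi(u)\ge\sum_{i\le3}\psi(\nu_i),\qquad\psi(\nu):=\phi\Big(\frac\nu{1+\nu}\Big)=\log(1+\nu)-\frac\nu{1+\nu}\ge0.$$

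*Suppose that $\|u\|^2\ge2S$.* Then $\nu_1+\nu_2+\nu_3\ge\frac32$ by (18). We have $\psi'(\nu)=\nu/(1+\nu)^2$. If some $\nu_i\ge2$, then $\Psi(u)\ge\psi(2)>0.4$.

Otherwise, note that $\psi'\le\frac29$ on $(-1,\frac12]$ and $\psi'\ge\frac29$ on $[\frac12,2]$. Hence $\psi(\nu)\ge\psi(\frac12)+\frac29(\nu-\frac12)$ on $(-1,2]$, and
$$\Psi(u)\ge3\psi(\tfrac12)=3\log\tfrac32-1>0.216 .$$
In both cases (15) gives the first alternative.

*Suppose that $\|u\|^2<2S$.* Since $\beta_\ell\le\frac15$ for $\ell\ge1$, we have $S\le\bar u^2+\frac15(\|u\|^2-\bar u^2)$. Hence
$$\|u\|^2<\tfrac83\,\bar u^2. \tag{19}$$
Next we center at the nearest round metric, as in [BE]. By (16), the mean of $u_{\gamma_\xi}$ tends to zero as $|\xi|\to1$. So the mean attains a maximum on the conformal orbit of $u$. Replace $u$ by a maximizer; this preserves (19).

Differentiating along the conformal vector field $\nabla x_i$ gives
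$$0=\int\Big(\nabla x_i\cdot\nabla u-\frac12x_iu\Big)=\frac52\int x_iu .$$
Thus $u\perp\mathcal H_1$. Normalizing $\bar u=1$ gives (17). ∎

### 4.3. A test operator

Assume (17), and write
$$X=\|v\|^2,\qquad N=\int v^2\le\frac3{35}X .$$

**Lemma 7.** *Let $\theta,\delta\in[0,1]$ satisfy $\theta\sqrt N\le\frac3{19}$. Put*
$$c_0=\frac{25}{16}+\frac{19}{80}\delta-(1-\theta)^2,\qquad\rho=\frac{32\,c_0}{35-3\delta}.$$
*Then*
$$\Psi(u)-\Psi_0\ge F_{\theta,\delta}(X):=\log\frac{1+\rho X}{1+X}-\frac{33}{70}\theta^2X-\frac{19}{160}\delta^2. \tag{20}$$

*Proof.* Let $D$ act on $\mathcal H_\ell$ by the scalar $c_\ell$, where $c_0>0$ is as above and
$$c_1=\frac54,\qquad c_\ell=\frac{1-\delta\beta_\ell}{1-\beta_\ell}\quad(\ell\ge2).$$
Since $c_\ell-1=O(\ell^{-2})$, the operator $D$ is admissible. Let $U$ be the identity on every $\mathcal H_\ell$ with $\ell\ne1$, and let
$$Ux_i=w_i:=x_i(1+\theta v).$$
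We apply Lemma 5 to $C=UDU^*$. Put $\epsilon=q(1)=1-\bar V$.

**(a) The diagonal part.** By the addition theorem for spherical harmonics, the compression of $K$ to $\mathcal H_\ell$ has trace $d_\ell\beta_\ell\bar V$. Therefore
$$\mathcal G(D)=\sum_{\ell\ge0}d_\ell\big[\log c_\ell-(c_\ell-1)(1-\beta_\ell)-\epsilon(c_\ell-1)\beta_\ell\big].$$
The term $\ell=0$ is $\log c_0-\epsilon(c_0-1)$. The term $\ell=1$ is $4\phi(\frac15)-\frac15\epsilon$. For $\ell\ge2$ the bracket equals
$$\phi(\beta_\ell)-\phi(\delta\beta_\ell)-\epsilon(1-\delta)\frac{\beta_\ell^2}{1-\beta_\ell}.$$
By (13) and the choice of $c_0$, the total coefficient of $-\epsilon$ is
$$c_0-\tfrac45+\tfrac{19}{80}(1-\delta)=1-(1-\theta)^2 .$$
Using (14), we obtain
$$\mathcal G(D)\ge\Psi_0+\log c_0-\tfrac{19}{160}\delta^2-\big(1-(1-\theta)^2\big)\epsilon. \tag{21}$$

**(b) The trace term in (9).** Write $f\otimes f=\langle f,\cdot\rangle f$. Since $\|x_i\|^2=\frac54=c_1$, the part of $D$ on $\mathcal H_1$ is $\sum x_i\otimes x_i$. Hence
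$$C-D=\sum_i(w_i\otimes w_i-x_i\otimes x_i).$$
Now $1+\theta v=(1-\theta)+\theta u$ and $(1-K)u=0$, so $q(1+\theta v)=(1-\theta)^2\epsilon$. By (12),
$$\operatorname{Tr}\big((1-K)(C-D)\big)=\sum_i\big(q(w_i)-q(x_i)\big)=4\theta^2N-\big(1-(1-\theta)^2\big)\epsilon. \tag{22}$$

**(c) The determinant of $U$.** The operator $U$ is block triangular, and
$$\det U=\det(I_4+\theta Z),\qquad Z_{ij}=4\int vx_ix_j .$$
The matrix $Z$ is symmetric, and it is traceless because $\bar v=0$. Let $|Z|$ be its Frobenius norm. The fourth moments of $\sigma$ give $\int(x^TZx)^2=|Z|^2/12$. By Cauchy–Schwarz,
$$|Z|^2=4\int v\,x^TZx\le4\sqrt N\,\frac{|Z|}{\sqrt{12}},\qquad\text{so}\qquad|Z|^2\le\frac43N .$$
The four eigenvalues $z_i$ of $Z$ sum to zero, so $z_i^2\le\frac34|Z|^2\le N$. Thus $|\theta z_i|\le\frac3{19}$. In particular $U$ is invertible and $C$ is admissible.

For $|y|\le\frac3{19}$, the power series of $\phi$ gives
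$$2\phi(y)\le y^2\Big(1+\frac{2|y|}{3(1-|y|)}\Big)\le\frac98y^2.$$
Consequently
$$2\log\det U=-2\sum_i\phi(-\theta z_i)\ge-\tfrac32\theta^2N. \tag{23}$$

**(d) Conclusion.** Insert (21)–(23) in (9). The terms containing $\epsilon$ cancel, and we get
$$\mathcal G(C)\ge\Psi_0+\log c_0-\tfrac{19}{160}\delta^2-\tfrac{11}2\theta^2N .$$
Since $u\perp\mathcal H_1$, we have $Uu=u$. Also $c_\ell\le c_2=(35-3\delta)/32$ for $\ell\ge2$. Hence
$$\langle u,C^{-1}u\rangle=\langle u,D^{-1}u\rangle\ge\frac1{c_0}+\frac{32X}{35-3\delta}=\frac{1+\rho X}{c_0}.$$
Now (20) follows from (8), together with $\|u\|^2=1+X$ and $N\le\frac3{35}X$. ∎

### 4.4. Completion of the proof

In the first alternative of Lemma 6, (11) holds because $\mathsf d\le1$. In the second, $X<\frac53$ and $\mathsf d^2\le\min(X,1)$. We cover this range with two choices of parameters.

For $\rho\ge1$, the function $F_{\theta,\delta}$ is concave on $[0,\infty)$, because
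$$F_{\theta,\delta}''(X)=(1+X)^{-2}-(\rho^{-1}+X)^{-2}\le0 .$$
So it suffices to check endpoints. We use $\log y\ge2(y-1)/(y+1)$ for $y\ge1$.

**The range $0\le X\le\frac12$.** Take $\theta=\frac12$ and $\delta=0$. Then $\theta^2N\le\frac3{280}<(\frac3{19})^2$ and $\rho=\frac65$. We have $F(0)=0$ and
$$F(\tfrac12)=\log\frac{16}{15}-\frac{33}{560}\ge\frac2{31}-\frac{33}{560}>0.005 .$$
Hence $F(X)\ge X/100$ on this range.

**The range $\frac12\le X\le\frac53$.** Take $\theta=\frac25$ and $\delta=\frac23$. Then $\theta^2N\le\frac4{175}<(\frac3{19})^2$, and
$$c_0=\frac{1633}{1200},\qquad\rho=\frac{3266}{2475}>1.319,\qquad F(X)=\log\frac{1+\rho X}{1+X}-\frac{66}{875}X-\frac{19}{360}.$$
At the endpoints,
$$F(\tfrac12)>\log1.106-0.0378-0.0528>0.1006-0.0906=0.01,$$
$$F(\tfrac53)>\log1.199-0.1258-0.0528>0.1809-0.1786>0.002 .$$
Hence $F>\frac1{500}$ on this range.

This proves (11), and therefore (1). It also shows that $\Psi(u)=\Psi_0$ only when $X=0$, in which case $g$ has constant sectional curvature.

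Finally, the sharp Sobolev inequality of Aubin and Talenti on $S^3$ [Au] states that
$$\Big(\int f^6\Big)^{1/3}\le\int f^2+\frac43\int|\nabla f|^2. \tag{24}$$
For $f=u$ it reads $\overline R_g\operatorname{Vol}(g)^{2/3}\ge6\operatorname{Vol}(g_0)^{2/3}$. Together with (10), this gives
$$\mathcal D(g)\le e^{\Psi_0-\Psi(u)}\,\mathcal D(g_0)\le\mathcal D(g_0).$$
Equality forces constant curvature. Conversely, a constant curvature metric on $S^3$ is isometric to a multiple of $g_0$, and so gives equality. ∎

## 5. General conformal classes

We return to the notation of Section 2. Let $k_t$ be the heat kernel of $\Delta$.

*Proof of Theorem 2.* Take $P=\Delta+c$ with a constant $c\ge1$. For all $t>0$,
$$|k_t(x,x)-(4\pi t)^{-3/2}|\le\text{const}\cdot(t^{-1/2}+1).$$
Hence, uniformly in $x$,
$$m_P(x)=\int_0^\infty(e^{-ct}-1)(4\pi t)^{-3/2}dt+O(c^{-1/2})=-\frac{\sqrt c}{4\pi}+O(c^{-1/2}).$$
Fix $c$ so large that $m_P<0$ everywhere, and put $f=\sqrt{-m_P}$. Since $P-V\ge0$,
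$$-\int m_PV\,d\mu=\int Vf^2d\mu\le\langle f,f\rangle ,$$
and the right side does not depend on $u$. As $\Psi\ge0$, formula (3) gives
$$\mathcal D(u^4g_0)\le e^{1+\langle f,f\rangle}\det P\cdot\frac{\|u\|_{L^6}^2}{\langle u,u\rangle}.$$
The last quotient is bounded by the Sobolev embedding $H^1\subset L^6$. ∎

Now assume that $g_0$ has unit volume, and write $\bar u=\int u\,d\mu$. The Robin mass of $g_0$ is
$$m(x)=\int_0^\infty\big(k_t(x,x)-1-(4\pi t)^{-3/2}\big)dt .$$
Richardson [Ri] showed that $g_0$ is critical for $\mathcal D$ in its conformal class exactly when $m$ is constant.

**Proposition 8.** *If $m\equiv-a$ with $a>0$, then every $u>0$ satisfies*
$$\frac{\mathcal D(u^4g_0)}{\mathcal D(g_0)}\le\frac{\|u\|_{L^6}^2}{\bar u^2+a\int|\nabla u|^2d\mu}. \tag{25}$$

*Proof.* Take $P=\Delta+1$. Let $\varphi_j$ be the $L^2$-orthonormal eigenfunctions of $\Delta$ with eigenvalues $\lambda_j>0$. Define an admissible operator by
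$$C1=a,\qquad C\varphi_j=(1+\lambda_j^{-1})\varphi_j .$$
The definitions of $m_P$ and $m$ give
$$m_P=-a+1-\sum_j\frac{\varphi_j^2}{\lambda_j(1+\lambda_j)} .$$
Computing the trace in the orthonormal basis $1,\ \varphi_j/\sqrt{1+\lambda_j}$ of $\mathcal H$, we therefore find
$$\operatorname{Tr}\big(K(C-1)\big)=-\int m_PV\,d\mu .$$
Also $\langle u,C^{-1}u\rangle=\bar u^2/a+\int|\nabla u|^2d\mu$. When we combine (3) and (8), the potential cancels:
$$\frac{\det'\Delta_g}{\operatorname{Vol}(g)}\le\frac{ae\det P}{\det_2C}\cdot\frac1{\bar u^2+a\int|\nabla u|^2d\mu}.$$
For $u=1$ we have $K=P^{-1}$, and the equality case of Lemma 5 applies. So the constant $ae\det P/\det_2C$ equals $\det'\Delta_{g_0}$. Multiplying by $\operatorname{Vol}(g)^{1/3}=\|u\|_{L^6}^2$ gives (25). ∎

Expanding the right side of (25) to second order at $u=1$ produces the threshold $a\lambda_1=5$. This is the threshold in Richardson's criterion for a local maximum; see [Ok, §1.1].

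## 6. The cubic torus: proof of Theorem 3

Let $M=\mathbb R^3/\mathbb Z^3$. By translation invariance, $m\equiv-a$ is constant. We prove that
$$a>0.222\qquad\text{and}\qquad\|u\|_{L^6}^2\le\bar u^2+0.22\int|\nabla u|^2d\mu. \tag{26}$$
By Proposition 8, these give $\mathcal D(u^4g_0)<\mathcal D(g_0)$ for every nonconstant $u$, which is Theorem 3.

**The mass.** Let $\Theta(s)=\sum_{n\in\mathbb Z^3\setminus\{0\}}e^{-\pi s|n|^2}$. Substitute $s=4\pi t$ in the definition of $m$, and use Poisson summation for $s<1$. This gives
$$-4\pi a=\int_0^\infty\big(\Theta(s)-s^{-3/2}\big)ds=-3+\int_1^\infty(1+s^{-1/2})\Theta(s)\,ds\le-3+\frac2\pi\Theta(1).$$
Since $\Theta(1)=\big(\sum_{n\in\mathbb Z}e^{-\pi n^2}\big)^3-1<1.09^3-1<0.3$, we get $a>2.8/(4\pi)>0.222$.

**The Sobolev inequality.** Let $I(\tau)$ be the least perimeter of a subset of $M$ of volume $\tau$. We use three known facts.

1. $I$ is concave and symmetric about $\frac12$ ([BP]; see also [Mi, §2]).
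2. $I(\frac12)=2$ (Hadwiger [Ha]).
3. Balls are minimizing for $\tau\le0.12$, so that $I(\tau)=(36\pi\tau^2)^{1/3}$ in this range (Milman [Mi, Theorem 1.2]).

Facts 2 and 3 are often stated for the cube, which is equivalent by reflection and scaling [Mi, §1.2]. A recent preprint [OA] determines the whole profile, but we do not need it.

We compare $M$ with the three-sphere of radius $r=6/(5\pi)$, equipped with its uniform probability measure. A cap of angular radius $\alpha$ has measure and perimeter
$$\tau=\frac{\alpha-\sin\alpha\cos\alpha}\pi,\qquad I_S(\tau)=\frac53\sin^2\alpha .$$
We claim that $I\ge I_S$. By symmetry it suffices to consider $\tau\le\frac12$.

Since $d(\sin^3\alpha)/d\tau=\frac{3\pi}2\cos\alpha\le\frac{3\pi}2$, we have
$$I_S(\tau)^3\le\frac{125\pi^2}{12}\tau^2\le36\pi\tau^2.$$
This proves the claim for $\tau\le0.12$.

Next, $I_S'=\frac{5\pi}3\cot\alpha$ is decreasing, so $I_S$ lies below its tangent lines. At $\alpha=3\pi/8$,
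$$\tau=0.2624\ldots,\qquad I_S=1.4225\ldots,\qquad I_S'=2.1688\ldots$$
Hence $I_S(\tau)\le0.86+2.17\tau$. At $\tau=0.12$ this line has value $1.1204$, whereas $I(0.12)>1.17$. At $\tau=\frac12$ it has value $1.945<2$. By concavity, $I$ lies above the line on $[0.12,\frac12]$. The claim follows.

Let $u^*$ be the radially decreasing function on this sphere that is equimeasurable with $u$. Since $I\ge I_S$, the Pólya–Szegő principle in the form of Bérard and Meyer [BM] shows that the Dirichlet energy of $u^*$ is at most that of $u$. Apply (24), rescaled to radius $r$, to $u^*$. Then apply the Poincaré inequality on $M$, where $\lambda_1=4\pi^2$. We obtain
$$\|u\|_{L^6}^2\le\int u^2d\mu+\frac{4r^2}3\int|\nabla u|^2d\mu\le\bar u^2+\Big(\frac1{4\pi^2}+\frac{48}{25\pi^2}\Big)\int|\nabla u|^2d\mu .$$
The constant is $2.17/\pi^2<0.22$. This proves (26) and Theorem 3. ∎
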